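\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,parskip}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Neg}{Neg}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bA}{\mathbb{A}}
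\newcommand{\sK}{\mathsf{K}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title{A finite-dimensional index formula for maximally hypoelliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To every $*$-maximally hypoelliptic differential operator on a closed manifold we attach an explicit family of Hermitian matrices, affine in the principal symbol. From it we build a classical elliptic symbol with the same equivariant $K$-homology class. This gives a local index formula and a fixed point formula in terms of finite matrices. The filtration may be singular, and the manifold need not be orientable.
\end{abstract}

\section*{Introduction}

Let $M$ be a closed manifold whose vector fields are given weights by a filtration compatible with the Lie bracket. The principal symbol of a differential operator $D$ is then a family of invariant operators on nilpotent Lie groups. If the symbols of $D$ and $D^*$ are injective in the appropriate representations, then $D$ is Fredholm, and it is called $*$-maximally hypoelliptic \cite{AMY}. When the filtration comes from subbundles of $TM$, this is the Rockland condition.

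On contact manifolds the index of such operators was computed by van Erp \cite{vE} and by Baum and van Erp \cite{BvE}. Gorokhovsky and van Erp found a local formula \cite{GvE}, and recently a fixed point formula \cite{GvE26}.

For a filtration by subbundles of a spin$^c$ manifold, Mohsen \cite{M20} expressed the index through the quotient, or the spectral flow, of two families of operators on the $L^2$ spaces of the osculating groups. Kasparov \cite{K24} proved an equivariant theorem in which the symbol is a class in the $K$-theory of the $C^*$-algebra of these groups. The Baum--Douglas index problem \cite{BD} asks for a geometric cycle representing the $K$-homology class of $D$. Goffeng and Kuzmin \cite{GK} solved it under hypotheses which require the osculating groups to be mutually isomorphic and to have flat coadjoint orbits.

For singular filtrations, Mohsen \cite{M22} proved that
$$\Ind(D)=\Ind_{AS}\circ\,\mathrm{Ex}\circ\mu^{-1}([\sigma(D)]),$$
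where $\mathrm{Ex}$ is an excision map and $\mu$ is a localized Connes--Thom isomorphism. No formula is given there for $\mu^{-1}$, which has to be computed stratum by stratum in the unitary dual.

In this article we write down an ordinary elliptic symbol, acting between bundles of finite rank, which represents $D$. We describe it first for a filtration by subbundles. Let $D$ have order $k$ and act from $E^0$ to $E^1$. Let $\g_x$ be the osculating Lie algebra, with the Euclidean metric constructed in Section \ref{sec:model}. On its unit ball consider
$$A_x=\begin{pmatrix}0&\sigma_x(D)^*\\ \sigma_x(D)&0\end{pmatrix}+\frac{v\wedge+\,\iota_v}{(1-|v|^2)^{2k}},$$
acting on functions with values in the graded tensor product $\Lambda\g_x\hat\otimes(E^0_x\oplus E^1_x)$. Let $\Gamma$ be the grading and $P^-=\frac12(1-\Gamma)$. Let $P_N$ be the orthogonal projection onto
$$V_N=(1-|v|^2)^{2k}\cdot\{\text{polynomials of degree}\leq N\}.$$
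On $V_N$ we put
$$L_x=P_NA_xP_N+\Gamma(1-2P_m),\qquad c(\xi)=i(\iota_\xi-\xi\wedge).$$
In orthonormal frames, the entries of $L_x$ are affine in the coefficients of the symbol and polynomial in the structure constants of $\g_x$.

\begin{theorem*}
For $m$ large and $N$ large compared to $m$, the matrices $L_x$ are invertible. The operator $D$ has the same $K$-homology class as a classical elliptic operator with symbol
$$P^-\big(|\xi|-c(\xi)\big):\Neg(L_x)\to P^-V_N,$$
where $\Neg$ denotes the negative spectral subspace. If $\Pi_L$ and $\Pi_\Gamma$ are the negative spectral projections of $L_x+c(\xi)$ and $\Gamma+c(\xi)$, then
$$\Ind(D)=\int_{T^*M}\big(\ch\Pi_L-\ch\Pi_\Gamma\big)\Td(TM\otimes\C).$$
\end{theorem*}

Theorem \ref{thm:main} proves this for singular filtrations too, and equivariantly for a compact Lie group, with the corresponding fixed point formula. In the singular case the osculating groups are replaced by the tangent cones of \cite{Mcone}. Thus the spin$^c$ hypothesis and the infinite-dimensional operators disappear from the formula of \cite{M20}, and $\mu^{-1}$ disappears from that of \cite{M22}. Since \cite{BD} gives a cycle for every elliptic symbol, the Baum--Douglas problem is solved for all $*$-maximally hypoelliptic differential operators. As an application, we show that the regular points of odd homogeneous dimension do not contribute to the index.

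The result has two limitations. Unlike \cite{BvE,GK,GvE,GvE26,K24}, it does not cover pseudodifferential operators. Also, the thresholds for $m$ and $N$ come from compactness: we give the sufficient conditions \eqref{eq:thresholds}, but no numerical bounds.

Several ideas are borrowed. Adding a Clifford potential is Kasparov's dual Dirac construction \cite{K88}, versions of which appear in \cite{M20,K24}. The space of tangent cones is due to Mohsen \cite{Mcone}. An index formula involving the Pontryagin classes of its tangent bundle is mentioned, without a statement, in \cite[Section 2.2]{M26}. Our charts are those of Nagel, Stein and Wainger \cite{NSW}, treated as in Street \cite{St}. Reading an index from a finite Hermitian matrix is the idea behind the spectral localizer \cite{LS,Kaad} and the Wilson--Dirac operator, see for instance \cite{FM}. What is added here is the analysis of the model operators, uniformly over all scales and tangent cones, and their reduction to fixed spaces of polynomials.

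The plan of the article is the following.
\begin{enumerate}
\item Section \ref{sec:max} recalls maximal hypoellipticity and states the basic estimate.
\item Section \ref{sec:model} puts the rescalings of $D$ and their limits into one smooth family.
\item Section \ref{sec:fred} adds the potential and identifies the index of the resulting family with the Poincar\'e dual of $D$.
\item Section \ref{sec:finite} replaces this family by finite matrices.
\item Section \ref{sec:index} contains the index theorem and two consequences.
\item Appendix \ref{sec:app} proves the two analytic propositions.
\end{enumerate}

\section*{Notation}
\begin{itemize}
\item $M$ is a closed manifold of dimension $n\geq1$ with an action of a compact Lie group $\sK$, possibly trivial. Bundles and operators are equivariant. Metrics and connections are invariant.
\item Operators act on sections twisted by half-densities. We write $\nabla_X$ for the combination of a unitary connection with the Lie derivative, so that $\nabla_X^*=-\nabla_X$.
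\item $\Op:K^0_\sK(T^*M)\to K_0^\sK(M)$ sends the class of an elliptic symbol to the class of a pseudodifferential operator with this symbol. It is an isomorphism \cite{K88,K16}.
\item $\{S,T\}=ST+TS$. Constants $C$ may change from line to line.
\end{itemize}

\section{Maximally hypoelliptic operators}\label{sec:max}

\paragraph{Filtrations.} Let $\cF^1\subseteq\cdots\subseteq\cF^r=\mathcal X(M)$ be $C^\infty(M)$-modules of vector fields with $[\cF^i,\cF^j]\subseteq\cF^{i+j}$, where $\cF^i=\cF^r$ for $i>r$. We assume that each $\cF^i$ is generated by a finite-dimensional $\sK$-invariant subspace $\mathfrak v_i$. For trivial $\sK$ this is just finite generation. It also holds, by the Peter--Weyl theorem, if $\cF^i=C^\infty(M,H^i)$ for invariant subbundles $H^i\subseteq TM$. In this last case we call the filtration \emph{regular}.

Let $\g=\oplus_{i=1}^r\g_i$ be the free Lie algebra on $\oplus_i\mathfrak v_i$, with $\mathfrak v_i$ in degree $i$, modulo the elements of degree $>r$. Evaluating brackets gives an equivariant linear map $\beta:\g\to\mathcal X(M)$. The space $\beta(\g_i)$ generates $\cF^i$, and $\beta[v,w]=[\beta v,\beta w]$ when $\deg v+\deg w\leq r$. We fix an inner product making the $\g_i$ orthogonal. Let $\alpha_t$ be multiplication by $t^i$ on $\g_i$, and put $\beta_t=\beta\circ\alpha_t$.

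\paragraph{Operators.} Fix a homogeneous basis $(e_i)$ of $\g$. For a word $I=(i_1,\dots,i_l)$, let $|I|=\sum_j\deg e_{i_j}$ and $\nabla_I=\nabla_{\beta e_{i_1}}\cdots\nabla_{\beta e_{i_l}}$. Let $E=E^0\oplus E^1$ be a graded Hermitian bundle. An operator from $E^0$ to $E^1$ has order $\leq k$ if it can be written
\begin{equation}\label{eq:pres}
D=\sum_{|I|\leq k}f_I\nabla_I,\qquad f_I\in C^\infty(M,\mathrm{Hom}(E^0,E^1)).
\end{equation}
After averaging, we suppose that $\sum f_I\,e_{i_1}\otimes\cdots\otimes e_{i_l}$ is $\sK$-invariant.

\begin{theorem}[\cite{AMY}, as recalled in {\cite[Section 1]{M22}}]\label{thm:AMY}
There is a scale of Sobolev spaces $H^s_\cF$, with $H_\cF^0=L^2$ and $\bigcap_sH_\cF^s=C^\infty$, such that operators of order $\leq j$ map $H_\cF^{s+j}$ into $H_\cF^s$. For $D$ of order $\leq k$ the following are equivalent.
\begin{enumerate}
\item At every point, the principal symbol of $D$ is injective on the smooth vectors of every nontrivial irreducible representation in the Helffer--Nourrigat cone.
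\item For every $s$ and every distribution $u$, if $Du\in H_\cF^s$ then $u\in H_\cF^{s+k}$.
\end{enumerate}
\end{theorem}

From now on $k\geq1$ and $D$ is \emph{$*$-maximally hypoelliptic}, which means that $D$ and $D^*$ satisfy these conditions. We only use condition 2. Put $\cD=\left(\begin{smallmatrix}0&D^*\\D&0\end{smallmatrix}\right)$.

\begin{prop}\label{prop:est}
The operator $\cD$ is essentially self-adjoint with compact resolvent, and $\bigcap_l\Dom\cD^l=C^\infty(M,E)$. If $l\geq1$ and $|I|\leq lk$, then
\begin{equation}\label{eq:semi}
t^{|I|}\norm{\nabla_Iu}\leq C\big(\norm{(t^k\cD)^lu}+\norm u\big)
\end{equation}
for all smooth $u$ and $0<t\leq1$, with $C$ independent of $u$ and $t$.
\end{prop}

The proof is in Appendix \ref{sec:app}. Taking $l=1$ and replacing $t$ by $t\mu^{-1/k}$, we get
\begin{equation}\label{eq:param}
t^{|I|}\norm{\nabla_Iu}\leq C\mu^{|I|/k-1}\big(\norm{t^k\cD u}+\mu\norm u\big),\qquad |I|\leq k,\ \mu\geq1.
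\end{equation}

\paragraph{The $K$-homology class.} For a self-adjoint operator $S$ one has the strongly convergent integral
\begin{equation}\label{eq:int}
S(1+S^2)^{-1/2}=\frac1\pi\int_0^\infty\sum_\pm(S\pm i\lambda)^{-1}ds,\qquad\lambda=\sqrt{1+s^2}.
\end{equation}
If $f\in C^\infty(M)$, then $[\cD,f]$ has order $\leq k-1$. By \eqref{eq:param}, the compact operator $[f,(\cD\pm i\lambda)^{-1}]$ has norm $O(\lambda^{-1-1/k})$. So $\cD(1+\cD^2)^{-1/2}$ commutes with $f$ modulo compact operators. It defines a class $[D]\in K_0^\sK(M)$, whose image in $R(\sK)$ is $\ker D-\ker D^*$. Replacing $\cD$ by $t^k\cD$ does not change this class.

\section{Model operators}\label{sec:model}

\paragraph{Tangent cones.} Let $\Gr$ be the Grassmannian of subspaces $\h\subseteq\g$ of codimension $n$, and let $Y=M\times\Gr\times[0,1]$. Let $\tau\to Y$ be the bundle with fibre $\h^\perp$ over $z=(x,\h,t)$. We write $p$ for the orthogonal projection onto $\h^\perp$ and $B_z$ for its open unit ball.

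For $t>0$ the evaluation $\beta_{t,x}:\g\to T_xM$ is onto. Let $\h_{x,t}$ be its kernel. Put
$$Z_+=\{(x,\h_{x,t},t):x\in M,\ 0<t\leq1\},\qquad Z=\overline{Z_+},\qquad Z_0=Z\setminus Z_+ .$$
The space $Z$ is compact, and $Z_0$ is its part over $t=0$. The points of $Z_0$ are the tangent cones of \cite{Mcone}.

\begin{lem}\label{lem:charts}
After multiplying the inner product of $\g$ by a large constant, there are vector fields $X^z_w$ on $\overline{B_z}$, linear in $w\in\g$ and jointly smooth in $z\in Y$ and $v\in\overline{B_z}$, with the following properties.
\begin{enumerate}
\item For every $v$, the map $w\mapsto X^z_w(v)$ restricts to an automorphism of $\h^\perp$.
\item If $z\in Z_+$, then $\Phi_z(v)=\exp(\beta_tv)x$ embeds $\overline{B_z}$ in $M$, and $\Phi_z^*(\beta_tw)=X^z_w$.
\item If $t=0$, then
\begin{equation}\label{eq:X}
X^z_w(v)=\Big(p\,\frac{e^{\ad v}-1}{\ad v}\Big|_{\h^\perp}\Big)^{-1}p\,e^{\ad v}w .
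\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $v,w$ be homogeneous, with $d=\deg v+\deg w$. If $d\leq r$, put $C_{y,t}(v)w=[v,w]$. If $d>r$, write $[\beta v,\beta w](y)=\beta(b_y(v,w))(y)$, with $b_y(v,w)\in\g_r$ bilinear, smooth in $y$ and equivariant. Then put $C_{y,t}(v)w=t^{d-r}b_y(v,w)$. Extending bilinearly, we have
$$[\beta_tv,\beta_tw](y)=\beta_{t,y}\big(C_{y,t}(v)w\big),\qquad C_{y,0}(v)=\ad v .$$
Let $\varphi_s$ be the flow of $\beta_tv$. Define $U(s)\in\mathrm{GL}(\g)$ by $U'=UC_{\varphi_s(x),t}(v)$ and $U(0)=1$, and put $J=\int_0^1U(s)ds$. These matrices are smooth in $(x,t,v)$, including at $t=0$, and equal $1$ at $v=0$. So, for $v$ in a ball whose radius is independent of $z$, we can define
$$X^z_w(v)=(pJ|_{\h^\perp})^{-1}pU(1)w,$$
and properties 1 and 3 hold.

Let $z\in Z_+$. Differentiating in $s$ shows that $(\varphi_s^*\beta_tw)(x)=\beta_{t,x}U(s)w$. By the variation of constants formula,
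$$d\Phi_z(w')=d\varphi_1\,\beta_{t,x}Jw',\qquad(\beta_tw)(\Phi_z(v))=d\varphi_1\,\beta_{t,x}U(1)w .$$
Since $\ker\beta_{t,x}=\h$, the map $\Phi_z$ is a local diffeomorphism on this ball, and $\Phi_z^*(\beta_tw)=X^z_w$.

It remains to prove injectivity on a smaller ball. Since $X_w^z(0)=w$ for $w\in\h^\perp$, the inverse function theorem applies to $(v,w)\mapsto(v,\exp(X_w^z)v)$ at the origin, uniformly in $z\in Y$. So, given $\eta>0$, there is $\rho>0$ such that any $v\neq v'$ of norm $\leq\rho$ satisfy $v'=\exp(X_w^z)v$ for some $w\in\h^\perp$ with $0<|w|\leq\eta$. If $\Phi_z(v)=\Phi_z(v')$, then $\beta_tw$ has a nonconstant orbit $y(s)$ with $y(1)=y(0)$. But $\beta_tw$ has $C^1$ norm $O(\eta)$. For small $\eta$ the orbit stays in a coordinate chart, where $|\dot y(s)-\dot y(0)|\leq\frac12|\dot y(0)|$ for $0\leq s\leq1$ by Gronwall's lemma. This is a contradiction. Finally, we rescale the inner product so that $\rho$ becomes $1$.
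\end{proof}

\paragraph{The rescaled operators.} The map $(x,t,v)\mapsto\exp(\beta_tv)x$ is smooth on $M\times[0,1]\times\g$. Identify the pull-back of $E$ with $E_x$ by parallel transport along the rays of $\g$. The connection form $\theta_{x,t}$ on $\g$ is then smooth in all variables and vanishes at $t=0$. On $L^2(B_z,E_x)$ define
$$\nabla^z_w=X^z_w+\tfrac12\operatorname{div}X^z_w+\theta_{x,t}(X^z_w),\qquad D_z=\sum_{|I|\leq k}t^{k-|I|}f_I(\exp(\beta_tv)x)\nabla^z_I,$$
and $\cD_z=\left(\begin{smallmatrix}0&D_z^*\\D_z&0\end{smallmatrix}\right)$. The coefficients are smooth in $z\in Y$ and $v\in\overline{B_z}$.

For $z\in Z_+$, the chart $\Phi_z$ embeds $L^2(B_z,E_x)$ isometrically in $L^2(M,E)$. It identifies $\nabla_I^z$ with $t^{|I|}\nabla_I$, and $\cD_z$ with $t^k\cD$. We use this identification freely.

For $t=0$, the operator $D_z$ involves only the $f_I(x)$ with $|I|=k$ and the explicit vector fields \eqref{eq:X}. On $Z_0$ it is a limit of the operators $t^kD$, so it depends only on $D$ modulo operators of order $\leq k-1$. If $\h$ is the Lie algebra of a subgroup $H$ of $G=\exp\g$, then \eqref{eq:X} is the right action of $\g$ on $H\backslash G$ in the chart $v\mapsto H\exp v$. So $D_z$ is the principal symbol in the quasi-regular representation.

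Every $e_i$ has degree $\geq1$. By the Leibniz rule, for a smooth function $f$ on $B_z$,
\begin{equation}\label{eq:leib}
[\cD_z,f]\ \text{ is a sum of terms }\ b\,(\partial^\kappa f)\nabla^z_I,\qquad|\kappa|\geq1,\quad|\kappa|+|I|\leq k,
\end{equation}
where the coefficients $b$ are bounded independently of $z$ and $f$.

\paragraph{The regular case.} Suppose that $\cF^i=C^\infty(M,H^i)$. Identify $TM$ with the bundle of osculating Lie algebras $\g_x=\oplus_iH^i_x/H_x^{i-1}$ by a splitting. Then $\alpha_t^{-1}\beta_{t,x}$ is polynomial in $t$, and its value at $t=0$ is a surjective graded homomorphism $\g\to\g_x$. So $\h_{x,t}$ extends smoothly to $t=0$, the limit $\h_{x,0}$ is a graded ideal, and $Z_0\simeq M$. We give $\g_x\simeq\h_{x,0}^\perp$ the induced metric. The vector fields \eqref{eq:X} become the left-invariant vector fields of the osculating group in exponential coordinates, and $D_z=\sigma_x(D)$.

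\section{A family of Fredholm operators}\label{sec:fred}

For $z\in Y$ let $\cH_z=\Lambda_\C\h^\perp\otimes L^2(B_z,E_x)$, with the total grading $\Gamma$. Let $\gamma$ be the grading of the exterior algebra. We write $\cD_z$ and $\cD$ for $\gamma\otimes\cD_z$ and $\gamma\otimes\cD$. For $v,\xi\in\h^\perp$ put
$$\hat c(v)=v\wedge+\,\iota_v,\qquad c(\xi)=i(\iota_\xi-\xi\wedge).$$
These operators are self-adjoint, with squares $|v|^2$ and $|\xi|^2$. For fixed $v$ and $\xi$, the four operators $\hat c(v)$, $c(\xi)$, $\cD_z$, $\Gamma$ anticommute pairwise. With $\delta(v)=1-|v|^2$ and $q(v)=\delta(v)^{-2k}v$, define on test functions
$$A_z=\cD_z+\hat c(q),\qquad\bA_{z,\xi}=A_z+c(\xi).$$

\begin{prop}\label{prop:fred}
For $z\in Z$ the operator $A_z$ is essentially self-adjoint. Its resolvent is compact and norm continuous in $z\in Z$. There are $C$ and $\lambda_0$ such that
\begin{equation}\label{eq:weighted}
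\norm{\cD_zu}+\lambda^{1/2k}\norm{\delta^{-j}\nabla_I^zu}\leq C\norm{(A_z\pm i\lambda)u}
\end{equation}
for all $z\in Z_+$, all $\lambda\geq\lambda_0$, all test functions $u$, and all $j\geq1$ and $I$ with $j+|I|\leq k$.
\end{prop}

The proof is in Appendix \ref{sec:app}. Since $\bA^2=A^2+|\xi|^2$, the resolvent of $\bA$ is a continuous family of compact operators on $\tau|_Z$ which vanishes at infinity. So $\bA$ has an index
$$\Ind\bA\in KK^\sK(\C,C_0(\tau|_Z))=K^0_\sK(\tau|_Z).$$
For $t>0$, define $j_t:T^*M\to\tau|_Z$ by sending $(x,\xi)$ to the vector $\beta_{t,x}^*\xi\in\h_{x,t}^\perp$ over the point $(x,\h_{x,t},t)$.

\begin{theorem}\label{thm:dual}
For every $0<t\leq1$ one has $[D]=\Op(j_t^*\Ind\bA)$.
\end{theorem}

\begin{proof}
Fix $t$ and identify $T_xM$ and $T_x^*M$ with $\h_{x,t}^\perp$. The map $(x,\xi,v)\mapsto(x,\xi,\Phi_z(v))$, where $z=(x,\h_{x,t},t)$ and $|v|<1$, is an open embedding into $T^*M\times M$. Let $\mathcal E$ be the module of $C_0$-sections of $\Lambda_\C\h_{x,t}^\perp$ over its image, and put
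$$Q=\hat c(q(v))+c(\xi),\qquad F_1=Q(1+Q^2)^{-1/2}.$$
The pair $(\mathcal E,F_1)$ represents a Thom class $\vartheta\in K^0_\sK(T^*M\times M)$. The theorem follows from the next two lemmas. The first is Kasparov's duality \cite[Section 4]{K88}, and we recall the argument in order to fix the signs.

\begin{lem}
The inverse of $\Op$ is $y\mapsto\vartheta\otimes_{C(M)}y$.
\end{lem}
\begin{proof}
Write $y=\Op(b)$. The product is the index of a family of elliptic operators on $M$, parametrized by $(x,\xi)$, with symbol class $\vartheta\cdot b$. By excision and homotopy invariance of the family index \cite{AS,CS}, it is the index of a family on the $v$-spaces $T_xM$ with symbol $b(x,\eta)\cdot[\hat c(v)+c(\xi)]$, where $\eta$ is dual to $v$. The rotation $(\xi,\eta)\mapsto(-\eta,\xi)$ is homotopic to the identity and turns this symbol into $b(x,\xi)\cdot[\hat c(v)+c(-\eta)]$. The second factor is the symbol of $d+d^*+\hat c(v)$, whose kernel is spanned by the invariant $0$-form $e^{-|v|^2/2}$. So the index is $b$.
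\end{proof}

\begin{lem}
One has $\vartheta\otimes_{C(M)}[D]=j_t^*\Ind\bA$.
\end{lem}
\begin{proof}
The tensor product $\mathcal E\hat\otimes_{C(M)}L^2(M,E)$ is the module of $C_0$-sections of $j_t^*\cH$. Let $F$ and $F_2$ be the bounded transforms of $\bA$ and $t^k\cD$. By the criterion of Connes and Skandalis \cite[Appendix A]{CS}, it suffices to show that $F$ is an $F_2$-connection and that $\{F_1,F\}\geq0$ modulo compact operators. Put $R_\pm=(\bA\pm i\lambda)^{-1}$.

Let $e\in\mathcal E$ be smooth, compactly supported and of parity $\epsilon=\pm1$, and let $T_eu=e\otimes u$. The operator $C_e=\bA T_e-\epsilon T_et^k\cD$ has order $\leq k-1$ and compactly supported coefficients. We have
$$R_\pm T_e-T_e(\epsilon t^k\cD\pm i\lambda)^{-1}=-R_\pm C_e(\epsilon t^k\cD\pm i\lambda)^{-1}.$$
The left side is compact. By \eqref{eq:param}, the right side has norm $O(\lambda^{-1-1/k})$. So $FT_e-\epsilon T_eF_2$ is compact by \eqref{eq:int}, and so is its adjoint. This is the connection property.

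For positivity, note that $|\partial^\kappa q|\leq C(1+|q|)\delta^{-|\kappa|}$. Hence $|\partial_v^\kappa F_1|\leq C\delta^{-|\kappa|}$, uniformly in $\xi$. On test functions,
$$\{F_1,\bA\}=2Q^2(1+Q^2)^{-1/2}+\{F_1,\cD_z\}.$$
The first term is nonnegative. The second is estimated by \eqref{eq:leib} and \eqref{eq:weighted}, using $\norm{(A_z\pm i\lambda)u}\leq\norm{(\bA\pm i\lambda)u}$. If $u$ is a test function and $w=(\bA\mp i\lambda)u$, then $\norm u\leq\lambda^{-1}\norm w$, and for $\lambda\geq\lambda_0$ we obtain
$$\langle(R_\pm F_1+F_1R_\mp)w,w\rangle=\langle\{F_1,\bA\}u,u\rangle\geq-C\lambda^{-1-1/2k}\norm w^2 .$$
Such $w$ are dense. So the compact operator $\{F_1,R_++R_-\}$ is bounded below by $-C\lambda^{-1-1/2k}$. Splitting the integral \eqref{eq:int} at $s=s_0$, we see that $\{F_1,F\}\geq-Cs_0^{-1/2k}$ modulo compact operators. Now let $s_0\to\infty$.
\end{proof}
The two lemmas give $j_t^*\Ind\bA=\Op^{-1}[D]$.
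\end{proof}

\section{Reduction to finite dimensions}\label{sec:finite}

\paragraph{The matrix $L$.} Let $V_N\subset\cH_z$ consist of the functions $\delta^{2k}u$, where $u$ is a polynomial of ordinary degree $\leq N$ with values in $\Lambda_\C\h^\perp\otimes E_x$. These spaces form a smooth vector bundle over $Y$, preserved by $\Gamma$ and $c(\xi)$. Let $P_N$ be the orthogonal projection onto $V_N$.

The norm $\norm u_{H^k(B_z)}+\norm{\delta^{-2k}u}$, where $H^k$ is the classical Sobolev space, dominates the graph norm of $A_z$. In this norm, every element of $V_N$ is a limit of test functions, by cutting off near the boundary. Conversely, every test function $u$ is a limit of elements of $\bigcup_NV_N$, because $\delta^{-2k}u$ is a limit of polynomials in $C^k(\overline{B_z})$. Hence $\bigcup_NV_N$ is a core for $A_z$ when $z\in Z$.

For $m\leq N$ and every $z\in Y$, define Hermitian endomorphisms of $V_N$ by
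\begin{equation}\label{eq:L}
A_N=P_NA_zP_N,\qquad L_z=A_N+\Gamma(1-2P_m).
\end{equation}
They are smooth in $z$ and anticommute with $c(\xi)$.

\paragraph{Difference classes.} Let $h_s$, $0\leq s\leq1$, be a path of Hermitian endomorphisms of a vector bundle over a locally compact space. Suppose that $h_0$ and $h_1$ are invertible, and that all $h_s$ are invertible outside a fixed compact set. There the path identifies $\Neg h_1$ with $\Neg h_0$, so it defines a compactly supported class $[\Neg h_1]-[\Neg h_0]$. This class is homotopy invariant, and additive under direct sums and concatenation. It is unchanged by a continuous family of congruences $h_s\mapsto g_s^*h_sg_s$, because every maximal negative definite subspace projects isomorphically onto $\Neg h_s$. We write $[h_1:h_0]$ for the class of the straight segment.

\begin{theorem}\label{thm:finite}
There is $m_0$, and for each $m\geq m_0$ there is $N_0(m)$, such that for $N\geq N_0(m)$ the matrix $L_z$ is invertible for all $z\in Z$, and
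$$\Ind\bA=[L+c(\xi):\Gamma+c(\xi)]\in K^0_\sK(\tau|_Z).$$
\end{theorem}

\begin{proof}
Put $R=(\Gamma+\bA)^{-1}$, and on $V_N$ put $R_N=(\Gamma+A_N+c(\xi))^{-1}$. By anticommutation, both exist and have norm $\leq(1+|\xi|^2)^{-1/2}$. We claim that for $m\geq m_0$ and $N\geq N_0(m)$ one has, everywhere on $\tau|_Z$,
\begin{equation}\label{eq:thresholds}
\norm{(1-P_m)R}\leq\tfrac1{10},\qquad\norm{(R-R_N)P_m}\leq\tfrac1{10}.
\end{equation}
The first inequality holds for large $m$, because $R$ is a $C_0$-family of compact operators and $P_m\to1$ strongly. For the second, let $u\in V_{N'}$ and $N\geq N'$. Then $R_NP_N(\Gamma+\bA)u=u$, so for every $f$,
$$\norm{(R-R_NP_N)f}\leq2\norm{f-(\Gamma+\bA)u}.$$
Let $f$ run through a local orthonormal frame of $V_m$. By the core property, a choice of $u$ makes the right side as small as we like at a given point of $\tau|_Z$, and hence near that point. The claim follows from the compactness of $Z$ and the decay in $\xi$.

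The operator $\Theta=\Gamma-2R$ is the self-adjoint involution whose negative eigenspace is the graph of the part of $\bA$ going from even to odd vectors. So $\Ind\bA=[\Neg\Theta]-[\Neg\Gamma]$, which is the usual description of the index by the graph projection. By \eqref{eq:thresholds}, the operator $\Theta'=\Gamma-2P_mR_NP_m$ satisfies $\norm{\Theta-\Theta'}\leq\frac35$. The segment from $\Theta$ to $\Theta'$ therefore consists of invertible operators, and these differ from $\Gamma$ by $C_0$-families of compact operators. Since $\Theta'=\Gamma$ on $V_m^\perp$, we get
$$\Ind\bA=[\Theta'|_{V_m}:\Gamma|_{V_m}].$$

On $V_N\oplus V_m$ consider the path
$$h_s=\begin{pmatrix}\Gamma+A_N+c(\xi)&\sqrt s\,P_m\\ \sqrt s\,P_m&\frac12\Gamma\end{pmatrix},\qquad0\leq s\leq1.$$
Both diagonal blocks are invertible. Taking the two Schur complements, we see that $h_s$ is congruent to each of
$$\big(\Gamma+A_N+c(\xi)\big)\oplus\tfrac12\big(\Gamma-2sP_mR_NP_m\big),\qquad\big(\Gamma+A_N+c(\xi)-2s\Gamma P_m\big)\oplus\tfrac12\Gamma .$$
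The first is invertible at $s=1$, so $L+c(\xi)$ is invertible for every $\xi$, including $\xi=0$. Comparing the two paths gives
$$\Ind\bA=[L+c(\xi):\Gamma+A_N+c(\xi)].$$
Finally, $\Gamma+sA_N+c(\xi)$ is invertible for all $s$, so we may remove $A_N$ from the second entry.
\end{proof}

\paragraph{The elliptic symbol.} Wherever $L$ is invertible, put $W=\Neg L$ and $V^-=P^-V_N$, where $P^-=\frac12(1-\Gamma)$. The negative spectral projection of $L+c(\xi)$ is
\begin{equation}\label{eq:Pi}
\Pi_L=\tfrac12\Big(1-\big(L+c(\xi)\big)\big(L^2+|\xi|^2\big)^{-1/2}\Big),
\end{equation}
and $\Pi_\Gamma$ is given by the same formula with $\Gamma$ in place of $L$. Both extend smoothly to the radial compactification of $\tau$. At infinity in the direction of a unit vector $\omega$, both equal $\frac12(1-c(\omega))$.

\begin{lem}\label{lem:symbol}
The map $a(\xi)=P^-(|\xi|-c(\xi)):W\to V^-$ is invertible for $\xi\neq0$, and
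$$[L+c(\xi):\Gamma+c(\xi)]=[W,V^-,a].$$
\end{lem}

\begin{proof}
The left side is the difference of the ranges of $\Pi_L$ and $\Pi_\Gamma$, identified at infinity by the identity. Since $c(\xi)$ maps $W$ into $W^\perp$, formula \eqref{eq:Pi} gives $\langle\Pi_Lw,w\rangle\geq\frac12|w|^2$ for $w\in W$. The rank of $\Pi_L$ is constant in $\xi$. So $\Pi_L$ maps $W$ isomorphically onto its range, for all $\xi$ including infinity. The same holds for $\Pi_\Gamma$ and $V^-$. Taking adjoints, $P^-$ maps the range of $\Pi_\Gamma$ isomorphically onto $V^-$. At infinity the composition of these isomorphisms is $\frac12a(\omega)$.
\end{proof}

\section{Index theorem}\label{sec:index}

From now on we use only the matrices $L(x,\h)=L_{(x,\h,0)}$, and we regard $\tau$ and $V_N$ as bundles over $M\times\Gr$. The matrix $L(x,\h)$ is determined by \eqref{eq:X}, \eqref{eq:L} and the coefficients $f_I(x)$ with $|I|=k$. Define
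$$\varrho_t:T^*M\to\tau,\qquad\varrho_t(x,\xi)=(x,\h_{x,t},\beta_{t,x}^*\xi).$$
For a regular filtration, let $\varrho_0$ be the limit as $t\to0$ of the same map with $\beta_{t,x}$ replaced by $\alpha_t^{-1}\beta_{t,x}$. It identifies $T_x^*M$ with $\g_x$.

We give $\tau$ the connection obtained by projection from $\g$. Together with the connection of $E$, it induces a connection $\nabla$ on $V_N$. For $g\in\sK$, let $\mathcal N^g$ be the normal bundle of the fixed point set $M^g$. Over the fixed points, an invariant projection $\Pi$ has the Chern character form
$$\ch_g\Pi=\tr\Big(g\,\Pi\exp\tfrac i{2\pi}(\Pi\nabla\Pi)^2\Big).$$
Cotangent bundles are oriented by $d\xi_1\wedge dx_1\wedge d\xi_2\wedge dx_2\wedge\cdots$.

\begin{theorem}\label{thm:main}
Let $D$ be a $\sK$-equivariant $*$-maximally hypoelliptic differential operator of order $k\geq1$ on a closed manifold $M$. Let $m\geq m_0$ and $N\geq N_0(m)$. For all sufficiently small $t>0$, the matrix $L(x,\h_{x,t})$ is invertible for every $x\in M$, and the following hold.
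\begin{enumerate}
\item In $K_0^\sK(M)$ one has $[D]=\Op\big(\varrho_t^*[W,V^-,a]\big)$.
\item For every $g\in\sK$,
$$\tr(g|\ker D)-\tr(g|\ker D^*)=\int_{T^*M^g}\varrho_t^*\big(\ch_g\Pi_L-\ch_g\Pi_\Gamma\big)\,\frac{\Td(TM^g\otimes\C)}{\ch_g\lambda_{-1}(\mathcal N^g\otimes\C)} .$$
\end{enumerate}
If the filtration is regular, one can take $t=0$, and $L(x,\h_{x,0})$ is the matrix $L_x$ of the introduction.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:finite}, $\norm{L_z^{-1}}$ is bounded on the compact set $Z$. Also $L_{(x,\h,t)}-L_{(x,\h,0)}=O(t)$ uniformly. So for small $t$ the segment from $L_{(x,\h_{x,t},t)}$ to $L(x,\h_{x,t})$ consists of invertible matrices anticommuting with $c(\xi)$. Part 1 now follows from Theorem \ref{thm:dual}, Theorem \ref{thm:finite} and Lemma \ref{lem:symbol}.

By part 1, the equivariant index of $D$ equals that of an elliptic operator with symbol $\varrho_t^*a$. The Atiyah--Segal--Singer formula \cite[III, Section 3]{AS} computes its character as the integral in part 2, with the equivariant Chern character of the symbol in place of the first factor. The projections $\Pi_L$ and $\Pi_\Gamma$ are smooth on the radial compactification and agree on its boundary. So the difference of their Chern character forms is integrable, and by Lemma \ref{lem:symbol} it represents this Chern character in relative cohomology.

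In the regular case, $\alpha_t$ is homotopic to the identity, so $\varrho_t$ is properly homotopic to $\varrho_0$. For small $t$ the homotopy stays over the set where $L$ is invertible.
\end{proof}

\paragraph{Even-dimensional spin$^c$ manifolds.} Let $\sK$ be trivial, and let $M$ be spin$^c$ of even dimension, with spinor bundle $S$ graded by $\gamma_S$. The pull-back of $V_N$ to $M$ is a Clifford module for $c$, so it has the form $S\otimes V'$. Since $L$ and $\Gamma$ anticommute with $c$, they have the form $\gamma_S\otimes L'$ and $\gamma_S\otimes\Gamma'$. The next statement replaces the spectral flow of \cite{M20} by an explicit difference of vector bundles.

\begin{cor}
The class $[D]$ is that of the Dirac operator twisted by $\Neg L'-\Neg\Gamma'$. In particular, with the Todd class of the spin$^c$ structure,
$$\Ind(D)=\int_M\big(\ch\Neg L'-\ch\Neg\Gamma'\big)\Td(TM).$$
\end{cor}

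\begin{proof}
Deform $L'$ to its sign and apply Lemma \ref{lem:symbol} with $\gamma_S\otimes1$ in place of $\Gamma$. This gives
$$[L+c(\xi):\gamma_S\otimes1+c(\xi)]=[\Neg L']\cdot[S^+,S^-,-c(\xi)].$$
The last factor is the symbol class of the Dirac operator. Subtract the same identity for $\Gamma$.
\end{proof}

\paragraph{Localization.} Let $M_{\mathrm{odd}}$ be the open set of points near which the filtration is regular and the homogeneous dimension $\sum_ii\dim(H^i/H^{i-1})$ is odd. Let $\omega_t$ be the density on $M$ obtained by integrating
$$\varrho_t^*\big((\ch\Pi_L-\ch\Pi_\Gamma)\Td(\tau\otimes\C)\big)$$
along the fibres of $T^*M$. By Theorem \ref{thm:main}, $\Ind(D)=\int_M\omega_t$ for small $t$.

\begin{cor}
For every open set $O$ containing $M\setminus M_{\mathrm{odd}}$, one has
$$\Ind(D)=\lim_{t\to0}\int_O\omega_t .$$
\end{cor}

\begin{proof}
The isometric automorphism $\alpha_{-1}$ of $\g$ acts on $\Gr$ and on $\tau$. Let it act trivially on $M$ and $E^0$, and by $(-1)^k$ on $E^1$. By \eqref{eq:X} it preserves $L$, and it preserves the connections. So it preserves the form being integrated.

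On $M_{\mathrm{odd}}$ the map $\h_{x,t}$ extends smoothly to $t=0$, so $\omega_t$ converges locally uniformly to the density $\omega_0$ defined by $\varrho_0$. There $\alpha_{-1}$ fixes $\h_{x,0}$ and reverses the orientation of $\h_{x,0}^\perp$. Hence $\omega_0=0$. It remains to note that $M\setminus O$ is a compact subset of $M_{\mathrm{odd}}$.
\end{proof}

For example, suppose that $n$ is odd and that $\cF^1$ spans $TM$ outside a closed set $\Sigma$. Then the index is determined by the principal part of $D$ in any neighbourhood of $\Sigma$. When $M_{\mathrm{odd}}=M$, we recover the vanishing of the index which follows from the heat expansion of Dave and Haller \cite{DH}.

\appendix
\section{Analytic estimates}\label{sec:app}

\begin{proof}[Proof of Proposition \ref{prop:est}]
By Theorem \ref{thm:AMY}, every $L^2$ solution of $\cD u=\pm iu$ is smooth, and therefore zero. So $\cD$ is essentially self-adjoint. The same theorem gives $\Dom\cD^l\subseteq H_\cF^{lk}$, hence $\bigcap_l\Dom\cD^l=C^\infty$. By the closed graph theorem,
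\begin{equation}\label{eq:basic}
\norm{Pu}\leq C\big(\norm{\cD^lu}+\norm u\big)\qquad\text{for }P\text{ of order }\leq lk .
\end{equation}
If $lk\geq r$, this applies to all vector fields, so the resolvent is compact by Rellich's theorem.

Put $j=|I|$. For $j=0$ there is nothing to prove, and for $j=lk$ the estimate \eqref{eq:semi} follows from \eqref{eq:basic}. Let $0<j<lk$ and $T=\nabla_I^*\nabla_I$. H\"older's inequality for the spectral measure of the Friedrichs extension of $T$ gives
$$\norm{\nabla_Iu}^2\leq\langle T^ku,u\rangle^{1/k}\norm u^{2-2/k}.$$
Suppose that $u$ lies in the spectral subspace $|\cD|\leq\lambda^k$, where $\lambda\geq1$. Since $T^k$ has order $\leq2jk$, we get $\norm{T^ku}\leq C\lambda^{2jk}\norm u$ from \eqref{eq:basic}. Hence $\norm{\nabla_Iu}\leq C\lambda^j\norm u$.

Now decompose a smooth section as $u=\sum_{\nu\geq0}u_\nu$, where $|t^k\cD|\leq1$ on $u_0$ and $2^{(\nu-1)k}<|t^k\cD|\leq2^{\nu k}$ on $u_\nu$ for $\nu\geq1$. Then
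$$t^j\norm{\nabla_Iu_\nu}\leq C2^{\nu j}\norm{u_\nu}\leq C2^{\nu(j-lk)}\big(\norm{(t^k\cD)^lu}+\norm u\big).$$
Summing over $\nu$ proves \eqref{eq:semi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fred}]
We construct an approximate inverse of $A_z+i\lambda$ by freezing the potential on small balls. The case of $-i\lambda$ is identical. Using local orthonormal frames of $\tau$ and $E$, we identify the balls $B_z$ with the unit ball $B\subset\R^n$, and the spaces $\cH_z$ with each other.

\emph{Step 1: a partition of unity.} For $0<\eta\leq\frac14$ there is a locally finite Whitney partition $\sum_\nu\chi_\nu^2=1$ of $B$ with the following properties \cite[Section 1.4]{Ho}. The function $\chi_\nu$ is supported in a ball of centre $v_\nu$ and radius $\eta\delta_\nu$, where $\delta_\nu=\delta(v_\nu)$. It satisfies $|\partial^\kappa\chi_\nu|\leq C_\kappa(\eta\delta_\nu)^{-|\kappa|}$. At most $C$ of the supports meet at any point. The constants do not depend on $\eta$. Consequently, if the operators $T_\nu$ take values in functions supported in $\operatorname{supp}\chi_\nu$, then
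\begin{equation}\label{eq:sum}
\Big\lVert\sum_\nu T_\nu\chi_\nu\Big\rVert\leq C\sup_\nu\norm{T_\nu}.
\end{equation}
For $\lambda\geq1$ put $q_\nu=q(v_\nu)$ and $\mu_\nu=(|q_\nu|^2+\lambda^2)^{1/2}$. On $\operatorname{supp}\chi_\nu$, the function $\delta$ is comparable to $\delta_\nu$, and
\begin{equation}\label{eq:freeze}
\delta_\nu^{-2k}\leq C\mu_\nu,\qquad|q-q_\nu|\leq C\eta\mu_\nu .
\end{equation}

\emph{Step 2: the points of $Z_+$.} Let $z\in Z_+$. On $\Lambda_\C\h^\perp\otimes L^2(M,E)$ put
$$R_\nu=\big(t^k\cD+\hat c(q_\nu)+i\lambda\big)^{-1}.$$
The constant matrix $\hat c(q_\nu)$ anticommutes with $\cD$. So $\norm{R_\nu}\leq\mu_\nu^{-1}$ and $\norm{t^k\cD R_\nu}\leq1$. Moreover $R_\nu$ commutes with $\cD^2$, and hence preserves smooth sections. By \eqref{eq:param} and \eqref{eq:freeze}, if $j\geq1$ and $j+|I|\leq k$, then
\begin{equation}\label{eq:piece}
\delta_\nu^{-j}\norm{t^{|I|}\nabla_IR_\nu}\leq C\mu_\nu^{j/2k}\mu_\nu^{-j/k}\leq C\lambda^{-1/2k}.
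\end{equation}
The operator $S_z=\sum_\nu\chi_\nu R_\nu\chi_\nu$ preserves test functions on $B$. On them $(A_z+i\lambda)S_z=1+T_z$, where
$$T_z=\sum_\nu\big([\cD_z,\chi_\nu]+\chi_\nu\hat c(q-q_\nu)\big)R_\nu\chi_\nu .$$
By \eqref{eq:leib}, \eqref{eq:sum}, \eqref{eq:freeze} and \eqref{eq:piece},
$$\norm{T_z}\leq C\big(\eta^{-k}\lambda^{-1/2k}+\eta\big).$$
Fix $\eta$, and then $\lambda_0$, so that $\norm{T_z}\leq\frac12$ for all $\lambda\geq\lambda_0$ and $z\in Z_+$. Then $A_z\pm i\lambda$ have dense range. So $A_z$ is essentially self-adjoint, and $(A_z+i\lambda)^{-1}=S_z(1+T_z)^{-1}$.

By \eqref{eq:sum} and \eqref{eq:freeze}, the operators $\delta^{-2k}S_z$ and $\lambda S_z$ are uniformly bounded. Hence so is $\cD_zS_z=1+T_z-(\hat c(q)+i\lambda)S_z$. The Leibniz rule, \eqref{eq:sum} and \eqref{eq:piece} give $\norm{\delta^{-j}\nabla^z_IS_z}\leq C\lambda^{-1/2k}$. This proves \eqref{eq:weighted}.

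\emph{Step 3: the points of $Z_0$.} Let $z_i\in Z_+$ converge to $z\in Z_0$, and let $f$ be a test function. Only finitely many $\nu$ contribute to $S_{z_i}f$, and they do not depend on $i$. For each $l$, the norms $\norm{\cD_{z_i}^{2l}\chi_\nu f}$ are bounded in $i$, because the coefficients are smooth on $Y$. Since $R_\nu$ commutes with $\cD^2$, the estimate \eqref{eq:semi} shows that $\nabla_I^{z_i}R_\nu\chi_\nu f$ is bounded in $L^2(B)$ for every $I$. By Lemma \ref{lem:charts}.1, the sequence $S_{z_i}f$ is bounded in every classical Sobolev space. Its supports lie in a fixed compact subset of $B$. So a subsequence converges in $C_c^\infty(B)$ to some $u$, and
$$\norm{(A_z+i\lambda)u-f}\leq\tfrac12\norm f .$$
Since test functions are dense, no nonzero vector is orthogonal to the range of $A_z+i\lambda$. Thus $A_z$ is essentially self-adjoint.

\emph{Step 4: compactness and continuity.} Let $z\in Z_+$, and let $u$ be a test function with $\norm{A_zu}+\norm u\leq1$. Regard $u$ as a section on $M$. By \eqref{eq:weighted}, $\norm{t^k\cD u}\leq C$. For $\mu\geq1$, let $u'$ be the component of $u$ in the spectral subspace $|t^k\cD|\leq\mu$. Then $\norm{u-u'}\leq C/\mu$. By \eqref{eq:semi} and Lemma \ref{lem:charts}.1, the restriction of $u'$ to $B$ is bounded in the classical space $H^1(B)$ by a constant depending only on $\mu$. By Rellich's theorem, all such $u$ lie in one compact subset of the Hilbert space, independent of $z$.

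Test functions form a common core, on which $z\mapsto A_zu$ is continuous. This has two consequences. First, the conclusion just obtained extends to all $z\in Z$ and all $u\in\Dom A_z$. Second, $(A_z\pm i)^{-1}$ is strongly continuous on $Z$. By the first, for every $\varepsilon>0$ there is a finite rank projection $P$ with $\norm{(1-P)(A_z\pm i)^{-1}}\leq\varepsilon$ for all $z$. Taking adjoints, $\norm{(A_z\pm i)^{-1}(1-P)}\leq\varepsilon$. By the second, $(A_z\pm i)^{-1}P$ is norm continuous. So the resolvent is compact and norm continuous.
\end{proof}

\end{document}
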